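\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmy}{Theorem}
\renewcommand{\thethmy}{\Alph{thmy}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Syz}{\mathrm{Syz}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Y}{\mathcal{Y}}

\begin{document}

\title[Degree bounds for Yoneda algebras]{Degree bounds for Yoneda algebras with applications to finite group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

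\subjclass[2020]{16E40, 16T05, 20G10, 13D02}
\keywords{Hopf algebra, Yoneda algebra, finite group scheme, finite generation, Castelnuovo--Mumford regularity}

\begin{abstract}
The cohomology ring of a finite group of order $D$ has regularity zero and is generated in degrees less than $D$, by a theorem of Symonds. We show that both statements fail for finite group schemes in every positive characteristic, and we find the bound that replaces them.

For each prime $p$ and all large $D$, we construct a local cocommutative Hopf algebra of dimension at most $D$ whose cohomology ring has a minimal generator in degree at least $2^{D^c}$, where $c>0$ depends only on $p$. Its regularity satisfies the same lower bound. Conversely, the cohomology ring of every finite group scheme of order $D$ is generated in degrees at most $2^{4D^2(\log_2D)^2}$. This is an effective form of the Friedlander--Suslin theorem, and it is optimal up to the exponent of $D$.
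\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The representation theory of a finite-dimensional Hopf algebra $H$ is studied geometrically through its cohomology ring
\[
\HH^*(H)=\Ext^*_H(\Bbbk,\Bbbk).
\]
For finite group schemes, the spectrum of this ring classifies the localizing tensor ideals of the stable category \cite{BIKP}. Liu, Wang and Zhang \cite[Theorem B]{LWZ} recently showed that, for local $H$, the monoidal category of complexes of injective $H$-modules is recovered from the Yoneda dg algebra $\Y(\Bbbk,\Bbbk)$ and its brace operations. The ring $\HH^*(H)$ is the cohomology of this dg algebra. It is the graded endomorphism ring of the tensor unit, and so it supplies the coordinates for tensor triangular geometry \cite{Bal}.

The first question about these coordinates is whether finitely many suffice. Etingof and Ostrik \cite{EO} conjectured that they always do; see \cite{Ber} for a recent account. For finite groups this is the theorem of Golod, Venkov and Evens \cite{Eve61}. For finite group schemes, or equivalently for cocommutative $H$, it is the theorem of Friedlander and Suslin \cite{FS}.

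The second question is in which degrees the generators lie. Write $\beta(H)$ for the least $b$ such that $\HH^*(H)$ is generated as an algebra in degrees at most $b$. For a nontrivial finite group $G$, Symonds \cite{Sym} proved Benson's regularity conjecture \cite{Ben} and deduced a degree bound:
\begin{equation}\label{eq:symonds}
\reg\HH^*(\Bbbk G)=0,\qquad \beta(\Bbbk G)\leq |G|-1 .
\end{equation}
His proof uses smooth actions on manifolds, and it does not apply to group schemes. The classes constructed in \cite{FS} generate a subalgebra over which the cohomology is finite, but they do not bound the remaining generators.

This article answers the second question for finite group schemes. The answer is very different from \eqref{eq:symonds}, already for infinitesimal unipotent group schemes of height one.

\begin{thmy}[= Theorem \ref{thm:lower}]\label{thmA}
For every prime $p$ there is a constant $c>0$ with the following property. For every sufficiently large $D$ there is a local cocommutative Hopf algebra $H$ over $\mathbb F_p$, with $\dim H\leq D$, such that
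\[
\beta(H)\geq 2^{D^c}\qquad\text{and}\qquad \reg\HH^*(H)\geq 2^{D^c}.
\]
One may take $H$ to be the restricted enveloping algebra of a metabelian restricted Lie algebra.
\end{thmy}

Thus the analogue of Benson's conjecture for finite group schemes is false at every prime. Moreover, no bound on the degrees of generators can be polynomial in the dimension, even for local Hopf algebras.

The proof has two steps. We first encode a matrix of linear forms as a module $M$ over a truncated polynomial algebra $A$, so that its kernel is a quotient of $\Ext^*_A(\Bbbk,M)$. We then form a smash product whose cohomology contains $\Ext^{*-1}_A(\Bbbk,M)$ as a direct summand. The smash product has dimension exponential in $\dim M$, so it is essential that $\dim M$ grows only linearly with the size of the matrix. This is achieved by a grading modulo $p$; see Proposition \ref{prop:module}. We apply the construction to the ideals of Mayr and Meyer \cite{MM,BS}.

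Our second result shows that nothing substantially worse can occur.

\begin{thmy}[= Theorem \ref{thm:upper}]\label{thmB}
Let $H$ be a cocommutative Hopf algebra of dimension $D\geq2$ over a field of positive characteristic. Then
\[
\beta(H)\leq 2^{4D^2(\log_2D)^2}.
\]
\end{thmy}

Let $\beta_p(D)$ be the largest value of $\beta(H)$ for cocommutative Hopf algebras of dimension at most $D$ in characteristic $p$. The two theorems give
\[
2^{D^c}\leq\beta_p(D)\leq 2^{D^3}\qquad\text{for all large }D .
\]
Theorem \ref{thmB} is deduced from Theorem \ref{thm:general}, which does not assume cocommutativity. That theorem turns any system of parameters for $\HH^*(H)$ into an explicit bound for $\beta(H)$.

Several ingredients come from earlier work. The realization of graded modules as Ext modules goes back to Bernstein--Gelfand--Gelfand \cite{BGG}, and to Avramov--Iyengar \cite{AI} for complete intersections. What is added here is the linear bound on the dimension and the passage to the cohomology ring of a Hopf algebra. The resolutions in Section \ref{sec:upper} are those of Benson and Carlson \cite{BC}. The parameters are built from the classes of \cite{FS}, the norm of Evens \cite{Eve63}, Dade's choice of invariants \cite{Sta}, and Chern classes in the manner of Quillen \cite{Qui}.

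We do not prove the Etingof--Ostrik conjecture for general Hopf algebras, nor do we find the exact exponent in the growth of $\beta_p(D)$. For that conjecture, Theorem \ref{thmA} shows that any effective version must allow degrees exponential in a power of the dimension.

\subsubsection*{The article is organized as follows.}
Section \ref{sec:prelim} fixes notation and states the results that we quote.

Section \ref{sec:modules} constructs the module attached to a matrix of linear forms.

Section \ref{sec:lower} passes from modules to Hopf algebras and proves Theorem \ref{thmA}.

Section \ref{sec:upper} proves Theorem \ref{thmB}.

Finally, Section \ref{sec:examples} gives an elementary family of positive regularity, treats Drinfeld doubles, and explains the role of the coproduct.

\subsubsection*{Conventions.}
The field $\Bbbk$ has characteristic $p>0$, and unadorned tensor products are over $\Bbbk$. Hopf algebras and their modules are finite-dimensional. For such a Hopf algebra, projective and injective modules coincide, and the tensor product of a projective module with any module, in either order, is projective. A finite group scheme is identified with its group algebra.

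\section{Generating degrees, regularity and syzygies}\label{sec:prelim}

This section collects what we need from the cohomology of group schemes and from commutative algebra.

\subsection{Generating degrees and parameters}
For a nonzero graded module $Y$ over a connected graded algebra $R$, let $\beta_R(Y)$ be the least $b$ such that $Y$ is generated in degrees at most $b$. This number does not increase on passing to a quotient of $Y$.

If $R$ is graded commutative and finitely generated, with maximal graded ideal $\mathfrak m$, its \emph{regularity} is
\[
\reg R=\max\{\,i+j\mid \HH^i_{\mathfrak m}(R)_j\neq0\,\}.
\]
Both $\beta(H)$ and $\reg\HH^*(H)$ are unchanged by extension of the ground field.

\begin{defn}
Classes $\zeta_1,\dots,\zeta_d\in\HH^*(H)$ of positive even degree are \emph{parameters} if $\Ext^*_H(\Bbbk,X)$ is a finitely generated $\Bbbk[\zeta_1,\dots,\zeta_d]$-module for every $H$-module $X$. We do not require them to be algebraically independent.
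\end{defn}

The following estimate is standard; compare \cite{Sym}.

\begin{lem}\label{lem:reg}
If $\HH^*(H)$ has $s$ parameters of degree $2$, then
\[
\beta(H)\leq\max\{2,\ \reg\HH^*(H)+s\}.
\]
\end{lem}

\begin{proof}
Put $R=\HH^*(H)$, and let $P$ be the polynomial ring on the parameters. Since
\[
\Bbbk\otimes^{\mathbb L}_PR\simeq\Bbbk\otimes^{\mathbb L}_P\mathbb R\Gamma_{\mathfrak m}R,
\]
the space $\Bbbk\otimes_PR$ is filtered by subquotients of $\Tor^P_i(\Bbbk,\HH^i_{\mathfrak m}(R))$ for $0\leq i\leq s$. By the Koszul complex, the $i$th of these vanishes in degrees above $(\reg R-i)+2i$. Hence $\beta_P(R)\leq\reg R+s$.
\end{proof}

\subsection{Infinitesimal group schemes}
We use the theorem of Friedlander and Suslin in the following form.

\begin{thm}[{\cite[Theorem 1.5]{FS}}]\label{thm:FS}
Let $G$ be an infinitesimal group scheme of height $h\geq1$. There is a subalgebra of $\HH^*(G)$, generated by finitely many classes of degrees $2p^{i-1}$ with $1\leq i\leq h$, over which $\HH^*(G,X)$ is finitely generated for every $G$-module $X$.
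\end{thm}

\begin{prop}\label{prop:infinitesimal}
Let $\Bbbk$ be algebraically closed. Let $G$ be an infinitesimal group scheme of order $p^s$ and height $h\geq1$, and let $\pi$ be a finite group acting on $G$. Put $e=2p^{h-1}$. Then $e\leq p^s$, and there are $\xi_1,\dots,\xi_s\in\HH^e(G)$ such that the products
\[
\prod_{g\in\pi}g\xi_i,\qquad 1\leq i\leq s,
\]
are parameters.
\end{prop}

\begin{proof}
The augmentation ideal of $\Bbbk[G]$ contains an element whose $p^{h-1}$th power is nonzero. Thus $p^s>p^{h-1}$, and so $e\leq p^h\leq p^s$.

Filter $\Bbbk[G]$ by the powers of its augmentation ideal. The associated graded Hopf algebra is commutative and generated by primitive elements of degree one. It is therefore the coordinate ring of a product of Frobenius kernels of $\mathbb G_a$, and its dual is the algebra $\Bbbk[u_1,\dots,u_s]/(u_1^p,\dots,u_s^p)$. The spectral sequence of the filtration \cite[I.9]{Jan} gives
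\[
\dim\HH^j(G)\leq\binom{j+s-1}{s-1}.
\]
Hence $Y_0=\operatorname{Proj}\HH^{\mathrm{ev}}(G)$ has dimension at most $s-1$. Raising the classes of Theorem \ref{thm:FS} to suitable powers shows that the elements of $\HH^e(G)$ have no common zero on $Y_0$.

Suppose that $\xi_1,\dots,\xi_{i-1}$ have been chosen. Let $Y_{i-1}\subseteq Y_0$ be the common zero set of the corresponding products; it is $\pi$-stable. Since $\Bbbk$ is infinite, we can choose $\xi_i\in\HH^e(G)$ that does not vanish identically on any irreducible component of $Y_{i-1}$. Each $g\xi_i$ has the same property, and so does their product. Thus the dimension drops at every step until the zero set is empty, and $Y_s=\emptyset$. It follows that $\HH^{\mathrm{ev}}(G)$ is finite over the subalgebra generated by the $s$ products. They are therefore parameters, by Theorem \ref{thm:FS}.
\end{proof}

\subsection{Degrees of syzygies}
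Let $F=(F_1,\dots,F_l)$ be a list of nonzero forms of positive degree in a standard graded polynomial ring. Its syzygy module is
\[
\Syz(F)=\Big\{(g_1,\dots,g_l)\ \Big|\ \sum_jg_jF_j=0\Big\},
\]
where a homogeneous syzygy has degree $\deg g_j+\deg F_j$. The \emph{size} of a form is its degree times its number of terms. The size of a list or a matrix of forms is the sum of the sizes of its nonzero entries.

\begin{thm}[Mayr--Meyer \cite{MM}, Bayer--Stillman \cite{BS}; see also \cite{Koh}]\label{thm:MM}
There is an integer $a$ with the following property. For every $r\geq1$ and every field, there is a list $F$ of forms in at most $ar$ variables, with $\size(F)\leq ar$, such that $\Syz(F)$ has a minimal generator of degree at least $2^{2^r}$.
\end{thm}

The forms in these examples have bounded degree and at most two terms. The number of forms and the number of variables are both linear in $r$.

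In the opposite direction we use Hermann's bound.

\begin{thm}[Hermann \cite{Her}; see {\cite[Theorem 3.2]{Asc}}]\label{thm:Hermann}
Consider a matrix with $m$ rows over a polynomial ring in $d\geq1$ variables over a field, with entries of degree at most one. Its kernel is generated by vectors whose entries have degree at most $(2m)^{2^d}$.
\end{thm}

\section{Modules arising from matrices of linear forms}\label{sec:modules}

In this section we attach to a list of forms a small module whose cohomology sees their syzygies. We first replace the forms by a matrix of linear forms. We then realize that matrix as a connecting homomorphism.

Throughout, $S=\Bbbk[z_1,\dots,z_n]$. The kernel of a matrix of linear forms is graded by the polynomial degree of the entries of a vector.

\subsection{Linearization}

\begin{lem}\label{lem:linear}
Let $F$ be a list of forms in $z_1,\dots,z_{n-1}$ with $\Syz(F)\neq0$. Suppose that the largest degree of a minimal generator of $\Syz(F)$ is $b$. Then there is a matrix $\phi$ of linear forms over $S$, with no zero row or column, such that
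\[
\size(\phi)\leq2\size(F)\qquad\text{and}\qquad\beta_S(\ker\phi)=b-1 .
\]
\end{lem}

\begin{proof}
Let $e_j=\deg F_j$, and introduce one unknown $w_j$ for each $j$. For each term $\tau=c_\tau z_{a_1}\cdots z_{a_{e_j}}$ of $F_j$, put $w_{j,\tau,0}=w_j$. Introduce further unknowns $w_{j,\tau,1},\dots,w_{j,\tau,e_j-1}$, subject to
\begin{equation}\label{eq:chain}
z_n\,w_{j,\tau,i}=z_{a_i}\,w_{j,\tau,i-1}\qquad(1\leq i\leq e_j-1).
\end{equation}
Here the indices $a_i$ depend on $\tau$. Impose one more equation,
\begin{equation}\label{eq:main}
\sum_j\sum_\tau c_\tau\,z_{a_{e_j}}\,w_{j,\tau,e_j-1}=0 .
\end{equation}
Let $\phi$ be the matrix of this system. It has no zero row or column. A term of $F_j$ contributes $2e_j-1$ terms to $\phi$, which gives the bound on the size.

The equations \eqref{eq:chain} imply
\[
z_n^{e_j-1}w_{j,\tau,e_j-1}=z_{a_1}\cdots z_{a_{e_j-1}}w_j .
\]
No $a_i$ equals $n$, so $w_j=z_n^{e_j-1}g_j$ for a unique $g_j\in S$. The solutions of \eqref{eq:chain} are therefore exactly
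\[
w_{j,\tau,i}=z_n^{e_j-1-i}z_{a_1}\cdots z_{a_i}\,g_j,
\]
with the $g_j$ arbitrary. Equation \eqref{eq:main} then reads $\sum_jg_jF_j=0$. Hence $\ker\phi\cong\Syz(F)\otimes\Bbbk[z_n]$, and a syzygy of degree $m$ corresponds to a vector of degree $m-1$.
\end{proof}

\subsection{Truncated polynomial algebras graded modulo $p$}
Let
\[
A=\Bbbk[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p).
\]
We grade $A$ by $\Gamma=(\mathbb Z/p)^n$, giving $x_i$ the $i$th basis vector as its degree. For a $\Gamma$-graded module $X$, let $\E(X)$ be the component of $\Ext_A^*(\Bbbk,X)$ of $\Gamma$-degree zero. This is Ext in the category of $\Gamma$-graded modules.

The ring $\HH^*(A)$ contains a polynomial ring $S=\Bbbk[z_1,\dots,z_n]$ on classes of cohomological degree $2$. It is a free $S$-module on the squarefree monomials in classes $y_1,\dots,y_n$ of degree $1$. This description includes $p=2$, where $z_i=y_i^2$. The $z_i$ have $\Gamma$-degree zero, while a nonempty squarefree monomial in the $y_i$ does not. Thus
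\[
\E(\Bbbk)=S,
\]
and $\E(X)$ is a direct summand of $\Ext^*_A(\Bbbk,X)$ as an $S$-module.

First let $n=1$, and put $U=xA$. There are exact sequences of graded modules
\[
\alpha\colon\ 0\to U\to A\to\Bbbk\to0,
\qquad
\omega\colon\ 0\to\Bbbk\to A\langle1\rangle\to U\to0 .
\]
Here $A\langle1\rangle$ is free on a generator of degree $1$, so that its socle has degree $p=0$ in $\Gamma$.

The module $A$ is injective, and its socle has degree $p-1\neq0$. Hence $\E(A)=0$, and the first sequence shows that $\E(U)$ is a free $\Bbbk[z]$-module on $\alpha$. The Yoneda product $\omega\alpha$ is represented by the beginning of the minimal resolution of $\Bbbk$. It is therefore nonzero, and we normalize $z$ so that $\omega\alpha=z$.

For general $n$, let $U_i$ be the module $U$ in the variable $x_i$, with the other variables acting as zero. For $i\neq i'$, let $U_{ii'}=U_{i'i}$ be the external tensor product of the copies of $U$ in the variables $x_i$ and $x_{i'}$. Thus $\dim U_i=p-1$ and $\dim U_{ii'}=(p-1)^2$.

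\begin{lem}\label{lem:cells}
The $S$-modules $\E(U_i)$ and $\E(U_{ii'})$ are free of rank one, on generators $\alpha_i$ and $\alpha_{ii'}=\alpha_{i'i}$ of degrees $1$ and $2$. There are classes of $\Gamma$-degree zero
\[
\omega_i\in\Ext^1_A(U_i,\Bbbk),\qquad \gamma_{ii'}\in\Ext^1_A(U_i,U_{ii'})
\]
such that $\omega_i\alpha_i=z_i$ and $\gamma_{ii'}\alpha_i=\alpha_{ii'}$.
\end{lem}

\begin{proof}
Apply the K\"unneth formula to the calculation in one variable. The classes $\alpha_i$ and $\omega_i$ are $\alpha$ and $\omega$ in the variable $x_i$. The class $\alpha_{ii'}$ is the external product of $\alpha_i$ and $\alpha_{i'}$, taken in increasing order of the indices. Up to sign, $\gamma_{ii'}$ is the external product of the identity of $U_i$ with $\alpha_{i'}$. We choose the sign so that the last identity holds.
\end{proof}

\subsection{The module of a matrix}
The classes $\omega_i$ provide multiplication by a single variable. The classes $\gamma_{ii'}$ let us identify the generators of $\E(U_i)$ and $\E(U_{i'})$, and hence add such terms together.

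\begin{prop}\label{prop:module}
Let $\phi\colon S^u\to S^v$ be a matrix of linear forms with no zero row or column, and suppose that $\ker\phi\neq0$. Then there is an $A$-module $M$ such that
\[
\dim M\leq p^2\size(\phi)
\qquad\text{and}\qquad
\beta_{\HH^*(A)}\big(\Ext^*_A(\Bbbk,M)\big)\geq2\beta_S(\ker\phi)+1-n .
\]
\end{prop}

\begin{proof}
Write the $j$th column of $\phi$ as $\sum_{i\in I_j}z_i\,c_{ji}$, where $I_j\subseteq\{1,\dots,n\}$ is nonempty and $0\neq c_{ji}\in\Bbbk^v$. Let $I_j'$ be the set of pairs $(i,i')$ of consecutive elements of $I_j$. Put
\[
M''=\bigoplus_j\bigoplus_{i\in I_j}U_i,
\qquad
M'=\Bbbk^v\oplus\bigoplus_j\bigoplus_{(i,i')\in I'_j}U_{ii'} .
\]
We define a class in $\Ext^1_A(M'',M')$ of $\Gamma$-degree zero by listing its nonzero components.
\begin{itemize}
\item From the summand $(j,i)$ of $M''$ to $\Bbbk^v$, the component is $c_{ji}\,\omega_i$.
\item To the summand $(j,i,i')$ of $M'$, the component is $\gamma_{ii'}$ from the summand $(j,i)$, and $-\gamma_{i'i}$ from the summand $(j,i')$.
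\end{itemize}
Let
\[
0\longrightarrow M'\longrightarrow M\longrightarrow M''\longrightarrow0
\]
be the corresponding extension of graded modules. Each of $v$, $\sum_j|I_j|$ and $\sum_j|I'_j|$ is at most $\size(\phi)$. Therefore
\[
\dim M\leq\big(1+(p-1)+(p-1)^2\big)\size(\phi)\leq p^2\size(\phi).
\]

By Lemma \ref{lem:cells}, an element of $\E(M'')$ is a family $(\alpha_iw_{ji})$ with $w_{ji}\in S$. The connecting homomorphism $\partial\colon\E(M'')\to\E(M')$ sends it to the element with components
\[
\sum_j\sum_{i\in I_j}z_i\,c_{ji}\,w_{ji}\in S^v,
\qquad
\alpha_{ii'}(w_{ji}-w_{ji'})\in\E(U_{ii'}).
\]
The components of the second kind vanish precisely when $w_{ji}$ is independent of $i$, say $w_{ji}=w_j$. The first component is then $\phi(w_1,\dots,w_u)$. Thus $\ker\partial\cong\ker\phi$, and a vector of polynomial degree $m$ has cohomological degree $2m+1$.

The long exact sequence gives a surjection $\E(M)\to\ker\partial$. Since $\E(M)$ is a direct summand of $\Ext^*_A(\Bbbk,M)$ over $S$, we obtain
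\[
\beta_S\big(\Ext^*_A(\Bbbk,M)\big)\geq2\beta_S(\ker\phi)+1,
\]
where the left side is measured in cohomological degree. Finally, $\HH^*(A)$ is generated over $S$ in degrees at most $n$. Passing from $S$ to $\HH^*(A)$ therefore lowers the generating degree by at most $n$.
\end{proof}

\section{Local Hopf algebras with generators in large degree}\label{sec:lower}

We now place $\Ext^*_A(\Bbbk,M)$ inside the cohomology ring of a Hopf algebra, in such a way that its generators remain indecomposable.

\subsection{The smash product of a module}
Regard $A$ as a Hopf algebra in which the $x_i$ are primitive. Let $M$ be an $A$-module, let $N=M^*$ be its dual, and put
\[
B=\operatorname{Sym}(N)/(y^p\mid y\in N),
\]
with the elements of $N$ primitive. Each $x_i$ acts on $B$ by the derivation extending its action on $N$. These derivations commute. Their $p$th powers are derivations that vanish on $N$, and so they are zero. Hence we may form the smash product
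\[
H_M=B\mathbin{\#}A .
\]
It is a cocommutative Hopf algebra of dimension $p^{n+\dim M}$. Indeed, it is the restricted enveloping algebra of the semidirect product of the abelian restricted Lie algebras $\langle x_1,\dots,x_n\rangle$ and $N$, each with zero $p$-map. The corresponding group scheme thus has height one. The ideal generated by $N$ is nilpotent with quotient $A$, so $H_M$ is local.

The Hopf algebra $H_M$ is graded, with $A$ in degree $0$ and $N$ in degree $1$. We call the induced grading on cohomology the \emph{weight}, and we normalize it to be nonnegative.

\begin{prop}\label{prop:weight}
The weight zero part of $\HH^*(H_M)$ is $\HH^*(A)$. As a module over this ring, the weight one part is isomorphic to $\Ext_A^{*-1}(\Bbbk,M)$. Consequently, for $M\neq0$,
\[
\beta(H_M)\geq1+\beta_{\HH^*(A)}\big(\Ext^*_A(\Bbbk,M)\big).
\]
\end{prop}

\begin{proof}
The Lyndon--Hochschild--Serre spectral sequence
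\[
E_2^{ij}=\Ext^i_A\big(\Bbbk,\HH^j(B)\big)\Longrightarrow\HH^{i+j}(H_M)
\]
is multiplicative and preserves weights. The space $\HH^0(B)=\Bbbk$ has weight zero, and $\HH^1(B)=N^*=M$ has weight one. By the bar construction, $\HH^j(B)$ has weights at least $j$.

The weight zero part of $E_2$ is therefore the row $j=0$, and the weight one part is the row $j=1$. In each of these two weights there is a single row, so there are no differentials and no extension problems. This proves the first two assertions.

Choose algebra generators of $\HH^*(H_M)$ of degree at most $\beta(H_M)$ that are homogeneous for the weight. A monomial of weight one in them consists of one generator of weight one and factors of weight zero. Hence the generators of weight one generate the weight one part as an $\HH^*(A)$-module.
\end{proof}

\subsection{The lower bound}

\begin{thm}\label{thm:transfer}
Let $F$ be a list of forms in $n-1$ variables over $\Bbbk$. Suppose that $\Syz(F)$ has a minimal generator of degree at least $b$, where $2b-n>2$. Then there is a local cocommutative Hopf algebra $H$ of the form $H_M$, of dimension $p^s$, such that
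\[
s\leq n+2p^2\size(F),\qquad \beta(H)\geq2b-n,\qquad \reg\HH^*(H)\geq2b-n-s .
\]
\end{thm}

\begin{proof}
Take $\phi$ from Lemma \ref{lem:linear} and $M$ from Proposition \ref{prop:module}, and put $H=H_M$. Then $\dim M\leq2p^2\size(F)$, which bounds $s$. Proposition \ref{prop:weight} gives
\[
\beta(H)\geq1+\big(2(b-1)+1-n\big)=2b-n .
\]

For the regularity, we may extend $\Bbbk$ to its algebraic closure. Proposition \ref{prop:infinitesimal}, with $h=1$ and $\pi$ trivial, provides $s$ parameters of degree $2$. Since $\beta(H)>2$, Lemma \ref{lem:reg} gives $\reg\HH^*(H)\geq\beta(H)-s$.
\end{proof}

\begin{thm}\label{thm:lower}
For every prime $p$ there is $c>0$ such that, for all sufficiently large $D$, some local cocommutative Hopf algebra $H=H_M$ over $\mathbb F_p$ satisfies
\[
\dim H\leq D,\qquad \beta(H)\geq2^{D^c},\qquad\reg\HH^*(H)\geq2^{D^c}.
\]
\end{thm}

\begin{proof}
Let $a$ be the constant of Theorem \ref{thm:MM}, and put
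\[
r=\left\lfloor\frac{\log_pD}{4ap^2}\right\rfloor .
\]
Apply Theorem \ref{thm:transfer} to the list $F$ of Theorem \ref{thm:MM}, with $n=ar+1$ and $b=2^{2^r}$. We have
\[
s\leq ar+1+2p^2ar\leq4ap^2r,
\]
so $\dim H\leq D$. For large $r$ we also have $n+s\leq b$. Thus both $\beta(H)$ and $\reg\HH^*(H)$ are at least $b=2^{2^r}$. Finally,
\[
2^r\geq\tfrac12D^{1/(4ap^2\log_2p)},
\]
so $c=1/(5ap^2\log_2p)$ has the required property.
\end{proof}

\section{Periodic resolutions and the upper bound}\label{sec:upper}

The upper bound is proved in two steps. For an arbitrary Hopf algebra, we use parameters to write the cohomology as the homology of a single matrix over a polynomial ring. For a finite group scheme of order $D$, we then find at most $\log_2D$ parameters, each of degree at most $2D$. The first of these two estimates is the more important, because Hermann's bound is doubly exponential in the number of variables.

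\subsection{A bound in terms of parameters}

\begin{thm}\label{thm:general}
Let $H$ be a Hopf algebra of dimension $D\geq2$, not necessarily cocommutative. Suppose that $\HH^*(H)$ has parameters $\zeta_1,\dots,\zeta_d$ of degrees at most $\delta$, where $d\geq1$. Then
\[
\beta(H)\leq(d+1)\,\delta\,\big(2D^{d(\delta+1)}\big)^{2^d}.
\]
\end{thm}

\begin{proof}
\emph{Step 1: one parameter.}
Put $X_0=\Bbbk$. Embed $X_j$ in $I^j=X_j\otimes H$ by means of an integral of $H$, and let $X_{j+1}$ be the cokernel. This gives an injective resolution of $\Bbbk$ with $\dim X_j=(D-1)^j$.

A class $\zeta$ of even degree $q\geq2$ is represented by a map $\Bbbk\to X_q$. Pulling back $I^{q-1}\to X_q$ along this map gives an extension
\[
0\to X_{q-1}\to L\to\Bbbk\to0 .
\]
Let $C$ be the complex
\[
I^0\longrightarrow I^1\longrightarrow\dots\longrightarrow I^{q-2}\longrightarrow L
\]
in degrees $0,\dots,q-1$. It is a shift of the cone of $\zeta$, and its cohomology is $\Bbbk$ in degrees $0$ and $q-1$. Moreover,
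\[
\dim C\leq D+D^2+\dots+D^{q-1}+(D^{q-1}+1)\leq D^{q+1}.
\]

Let $\epsilon$ be the composite $L\to\Bbbk\to I^0$, and let $z$ be a variable of degree $q$. The complex $C\otimes\Bbbk[z]$, with differential $d_C+z\epsilon$, is obtained by splicing copies of $C$. It is therefore a resolution of $\Bbbk$.

\emph{Step 2: a complex of injectives.}
Let $q_i=\deg\zeta_i$. Let $C_i$, $L_i$ and $\epsilon_i$ be attached to $\zeta_i$ as in Step 1, and put $K=C_1\otimes\dots\otimes C_d$. We claim that all terms of $K$ are injective.

For a bounded complex $Y$, the map induced by $Y\otimes\zeta_i$ on $\Ext^*_H(\Bbbk,Y)$ is multiplication by $\pm\zeta_i$. Hence $\Ext^*_H(\Bbbk,Y\otimes C_i)$ is, up to shifts, an extension of the kernel and the cokernel of $\zeta_i$ on $\Ext^*_H(\Bbbk,Y)$. By induction, for every module $X$, the $\Bbbk[\zeta_1,\dots,\zeta_d]$-module $\Ext^*_H(\Bbbk,X\otimes K)$ is finitely generated and is annihilated by a power of each $\zeta_i$. It is thus finite-dimensional.

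By duality, $\Ext^*_H(X,K)$ is finite-dimensional for every module $X$. Therefore $K$ is a perfect complex. Every term of $K$ except the top one, $L_1\otimes\dots\otimes L_d$, is a sum of tensor products with a projective factor, and so is projective. The top term consequently has finite projective dimension. Since $H$ is self-injective, it is projective. This proves the claim.

\emph{Step 3: the matrix.}
Let $P=\Bbbk[z_1,\dots,z_d]$, with $z_i$ of degree $q_i$. The tensor product of the $d$ resolutions from Step 1 is $K\otimes P$, with the $P$-linear differential
\[
d_K+\sum_iz_i\epsilon_i .
\]
By the K\"unneth formula and Step 2, it is an injective resolution of $\Bbbk$. Hence $\HH^*(H)$ is the homology of $\Hom_H(\Bbbk,K)\otimes P$. This is a free $P$-module of rank
\[
m\leq\dim K\leq D^{d(\delta+1)},
\]
and the entries of its differential have polynomial degree at most one.

By Theorem \ref{thm:Hermann}, the cycles are generated over $P$ by vectors of polynomial degree at most $(2m)^{2^d}$. We may replace these vectors by their homogeneous components for the cohomological degree. Since $K$ lies in degrees at most $d\delta$, the components have cohomological degree at most
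\[
d\delta+\delta(2m)^{2^d}.
\]

Each $z_i$ is a chain endomorphism of an injective resolution of $\Bbbk$. It therefore acts on $\HH^*(H)$ as multiplication by a class of degree $q_i$. These $d$ classes and the module generators just found generate $\HH^*(H)$ as an algebra.
\end{proof}

\subsection{Parameters for finite group schemes}

\begin{lem}\label{lem:chern}
Let $\Bbbk$ be algebraically closed, and let $\pi$ be a finite group whose Sylow $p$-subgroups have order $p^t$. Then $\HH^*(\pi)$ has $t$ parameters of degree at most $2|\pi|$.
\end{lem}

\begin{proof}
For $1\leq i\leq t$, let $\theta_i$ be the Chern class of index $|\pi|(1-p^{-i})$ of the complex regular representation, reduced modulo $p$. By finite generation \cite{Eve61}, it suffices to show that the $\theta_i$ have no common zero other than the origin on the cohomology variety of $\pi$.

By Quillen's theorem \cite{Qui}, every nonzero point of this variety comes from a nonzero point $v$ of the variety of an elementary abelian $p$-subgroup $E$. On $E$, the Chern roots of the regular representation of $\pi$ are the first Chern classes of the characters of $E$, each repeated $|\pi|/|E|$ times. The characters whose first Chern class vanishes at $v$ form a proper subgroup, of some index $p^i$ with $1\leq i\leq t$.

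Thus exactly $|\pi|(1-p^{-i})$ of the Chern roots are nonzero at $v$. The value of $\theta_i$ at $v$ is their product, which is nonzero.
\end{proof}

\begin{prop}\label{prop:parameters}
Let $G$ be a finite group scheme of order $D$ over an algebraically closed field. Then $\HH^*(G)$ has at most $\log_pD$ parameters, each of degree at most $2D$.
\end{prop}

\begin{proof}
Write $G=G^0\rtimes\pi$, where $G^0$ is infinitesimal of order $p^s$ and $\pi$ is a finite group. Let $\theta_1,\dots,\theta_t\in\HH^*(G)$ be the inflations of the classes of Lemma \ref{lem:chern}. If $s=0$, we are done. Otherwise, let $\xi_1,\dots,\xi_s\in\HH^e(G^0)$ be as in Proposition \ref{prop:infinitesimal}.

We recall the norm construction \cite{Eve63}. Represent $\xi_i$ by a chain map $Q\to\Bbbk[e]$, where $Q$ is a projective resolution of $\Bbbk$ over $G^0$. The tensor product $\bigotimes_{g\in\pi}{}^gQ$ of the conjugates of $Q$ is a complex of $G$-modules, in which $\pi$ permutes the factors with the Koszul sign. It is a resolution of $\Bbbk$. As $e$ is even, the tensor product of the conjugates of our chain map is a $G$-linear map to $\Bbbk[e|\pi|]$. It defines a class
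\[
\eta_i\in\HH^{e|\pi|}(G)
\]
whose restriction to $G^0$ is $\prod_{g\in\pi}g\xi_i$. Its degree is at most $p^s|\pi|=D$.

Let $X$ be a $G$-module, and let $R$ be the polynomial ring on $\eta_1,\dots,\eta_s$. Then $\HH^*(G^0,X)$ is a finitely generated $R$-module on which $\pi$ acts $R$-linearly. By Evens' theorem \cite{Eve61}, the second page
\[
\HH^*\big(\pi,\HH^*(G^0,X)\big)
\]
of the Lyndon--Hochschild--Serre spectral sequence is finitely generated over $\HH^*(\pi)\otimes R$. It is thus finitely generated over $R[\theta_1,\dots,\theta_t]$.

This noetherian ring acts on the whole spectral sequence, because its generators are classes in $\HH^*(G)$. Hence the limit page is finitely generated over it, and so is $\HH^*(G,X)$. The $\eta_i$ and $\theta_j$ are therefore parameters, and their number is $s+t\leq\log_pD$.
\end{proof}

\begin{thm}\label{thm:upper}
If $H$ is a cocommutative Hopf algebra of dimension $D\geq2$, then
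\[
\beta(H)\leq2^{4D^2(\log_2D)^2}.
\]
\end{thm}

\begin{proof}
We may assume that $\Bbbk$ is algebraically closed. If Proposition \ref{prop:parameters} produces no parameters, then $H$ is the group algebra of a group of order prime to $p$, and $\beta(H)=0$.

Otherwise put $\ell=\log_2D\geq1$, and apply Theorem \ref{thm:general} with $d\leq\ell$ and $\delta=2D$. Then $2^d\leq D$ and $(d+1)\delta\leq2D^2$. Therefore
\[
\log_2\beta(H)\leq1+2\ell+D\big(1+(2D+1)\ell^2\big)\leq4D^2\ell^2 . \qedhere
\]
\end{proof}

\section{Examples and the role of the coproduct}\label{sec:examples}

We end with three illustrations. The first disproves regularity zero without using Theorem \ref{thm:MM}. The second carries the lower bound over to factorizable Hopf algebras. The third identifies the step of our argument that is unavailable for finite groups.

\subsection{An elementary family of positive regularity}
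For $d\geq2$, consider the following forms, which appear in work of Caviglia \cite{Cav}:
\[
F=\big(x^d,\ y^d,\ xu^{d-1}-yv^{d-1}\big)\qquad\text{in }\Bbbk[x,y,u,v].
\]
They have size $4d$.

\begin{prop}
For $d>4p^2$, the Hopf algebra $H$ attached to $F$ by Theorem \ref{thm:transfer} satisfies
\[
\reg\HH^*(H)\geq2d^2-8p^2d-10>0 .
\]
\end{prop}

\begin{proof}
Let $J$ be the annihilator of $xu^{d-1}-yv^{d-1}$ in $\Bbbk[x,y,u,v]/(x^d,y^d)$. Taking the last coordinate gives a surjection $\Syz(F)\to J$ that lowers degrees by $d$.

Grade $J$ also by the total degree in $x$ and $y$. It vanishes in degrees less than $d-1$, since in these degrees the product can be computed in the polynomial ring. An element $\sum_ic_ix^iy^{d-1-i}$ with $c_i\in\Bbbk[u,v]$ lies in $J$ if and only if
\[
u^{d-1}c_{i-1}=v^{d-1}c_i\qquad(1\leq i\leq d-1).
\]
The lowest component of $J$ is therefore the free $\Bbbk[u,v]$-module on
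\[
\sum_{i=0}^{d-1}(xu^{d-1})^i(yv^{d-1})^{d-1-i}.
\]
This element is a minimal generator of $J$, of degree $d(d-1)$. Hence $\Syz(F)$ has a minimal generator of degree at least $d^2$.

Now apply Theorem \ref{thm:transfer} with $n=5$, $b=d^2$ and $s\leq5+8p^2d$.
\end{proof}

\subsection{Drinfeld doubles}
Let $H$ be cocommutative. As an augmented algebra, its Drinfeld double $\mathcal D(H)$ is a smash product of the dual Hopf algebra with $H$, and so it has $H$ as a retract. Thus $\HH^*(H)$ is a quotient of $\HH^*(\mathcal D(H))$, and
\[
\beta(\mathcal D(H))\geq\beta(H).
\]
Since $\dim\mathcal D(H)=(\dim H)^2$, the lower bound for $\beta$ in Theorem \ref{thmA} also holds among factorizable Hopf algebras, with $c/2$ in place of $c$.

\subsection{Why finite groups behave differently}
Over $\mathbb F_p$, the algebra $A$ is also the group algebra of $E=(\mathbb Z/p)^n$. The module $M$ of Proposition \ref{prop:module} therefore defines a finite $p$-group $M^*\rtimes E$, whose order is $\dim H_M$. The spectral sequence of this group has the same row $\Ext^*_A(\Bbbk,M)$ as the one in Proposition \ref{prop:weight}. Nevertheless, the cohomology of the group satisfies \eqref{eq:symonds}.

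What is missing for the group is the weight grading. In $H_M$ the elements $y\in N$ are primitive, so the scalings $y\mapsto\lambda y$ are Hopf automorphisms. They do not preserve the coproduct
\[
\Delta(y)=1\otimes y+y\otimes1+y\otimes y
\]
of a group algebra.

The same difference is visible in the brace operations computed in \cite[Subsection 6.3]{LWZ} for $\Bbbk[y]/(y^2)$ in characteristic two. Let $\xi$ be the generator of degree one of the normalized Yoneda algebra. For the primitive coproduct, the first brace of $\xi$ with itself is zero. For the group coproduct it equals $\xi$, which rules out any compatible grading with $\xi$ of weight one. Theorems \ref{thmA} and \ref{thmB}, together with \eqref{eq:symonds}, measure the gap between the two classes of Hopf algebras: the degrees of generators are at most linear in the dimension for groups, and can be exponential in a power of it for restricted enveloping algebras.

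\end{document}
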